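\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\renewcommand{\div}{\mathop{\rm div}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\reals}{{\bf R}}
\newcommand{\complexes}{{\bf C}}
\providecommand{\qed}{\vrule height 6pt depth 0pt width 3pt}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[\hskip\labelsep
{\it #1. }]}{\hfill\qed\goodbreak\end{trivlist}}
\newenvironment{remark}[1][Remark]{\begin{trivlist}\item[\hskip\labelsep
{\it #1. }]}{\goodbreak\end{trivlist}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}
\title{The Green function for elliptic systems in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which elliptic systems with a bounded measurable scalar weight
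have a Green function bounded by $C|x-y|^{2-n}$ when $n\geq3$. The bound
fails for isotropic elasticity. For every Poisson ratio and every
$q>2n/(n-2)$ there is a shear modulus with three values for which a solution
of finite energy is not in $L^q$. The Stokes system with variable viscosity
has such solutions too. For strongly elliptic systems, the bound holds for all
weights if and only if the system is triangular. For complex conductivities
with values in a sector, we find the optimal integrability exponent of
solutions. The singular solutions are obtained from self-similar networks by
a perturbation argument.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded Lipschitz domain in $\reals^n$, $n\geq3$, whose
boundary is divided into a Dirichlet part $D$ and a Neumann part $N$. For a
system $L=\div A\nabla$ with bounded measurable coefficients, consider the
mixed problem
\begin{equation}\label{MP}
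\left\{\begin{array}{ll}
Lu=f\qquad&\mbox{in }\Omega\\
u=0&\mbox{on }D\\
\partial u/\partial\nu=0\qquad&\mbox{on }N,
\end{array}\right.
\end{equation}
where $\partial/\partial\nu$ is the conormal derivative. We ask when its
Green function satisfies
\begin{equation}\label{GB}
|G(x,y)|\leq C|x-y|^{2-n}.
\end{equation}

In the plane, Taylor, Kim, and Brown \cite{TKB} prove the corresponding
logarithmic bound with no structural assumption on the system. Their model is
the Lam\'e system with variable Lam\'e parameters. They identify the absence
of Green function estimates as the main obstacle to studying the mixed problem
for systems in higher dimensions. By De Giorgi's example \cite{DG},
(\ref{GB}) cannot hold for all systems. The question is therefore whether it
holds for systems with structure, and above all for isotropic elasticity. We
prove three results.

\begin{enumerate}
\item For every Poisson ratio and every $q>2n/(n-2)$, there is an isotropic
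elastic medium with a solution of finite energy that is not locally in $L^q$.
Thus (\ref{GB}) fails, and isotropy gives no uniform gain over the Sobolev
embedding. The Stokes system with variable viscosity has equally singular
solutions.

\item Let ${\cal A}$ be a compact set of strongly elliptic tensors, for
example a single tensor. Consider all coefficients obtained by multiplying an
${\cal A}$-valued function by a scalar weight that is bounded above and
below. The estimate (\ref{GB}) holds for all of them if and only if
${\cal A}$ can be put in triangular form. So any coupling that is not
triangular, however weak, destroys the De Giorgi--Nash theorem.

\item For $\div\gamma\nabla u=0$ with a complex scalar conductivity
satisfying $|\arg\gamma|\leq\theta<\pi/2$, the supremum of the exponents $q$
for which all solutions are locally in $L^q$ is exactly
\begin{equation}\label{qtheta}
q_\theta=\frac{2n}{(n-2)(1-\cos\theta)}.
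\end{equation}
\end{enumerate}

All the examples come from one observation. A copy of a body at scale $\rho$
has $\rho^{n-2}$ times the stiffness of the original. When $n\geq3$, a small
copy of a device therefore puts almost no load on the device itself. If the
output of the device exceeds its input, as for a lever, it can drive a smaller
copy, which drives a still smaller one, and the displacement grows
geometrically. We first build such a cascade from rigid parts and elastic
links in empty space. We then show that its rate of growth survives when the
rigid parts are merely stiff and the empty space is merely soft.

For a real scalar equation with Dirichlet conditions, (\ref{GB}) is due to
Littman, Stampacchia, and Weinberger \cite{LSW} and to Gr\"uter and Widman
\cite{GW}. The scalar H\"older estimates for mixed conditions may be found in
Taylor, Ott, and Brown \cite{TOB} and ter Elst and Rehberg \cite{ER}.

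For systems, Hofmann and Kim \cite{HK} construct Green functions under the
hypothesis that solutions satisfy H\"older estimates, and Choi and Lee
\cite{CL} do so for the Stokes system. This hypothesis holds for symmetric
systems of small contrast, by work of Koshelev \cite{Ko}. Kang and Kim
\cite{KK} verify it in three dimensions for
$\nabla\times(a\nabla\times u)-\nabla(b\div u)$, an operator that has the form
of the Lam\'e operator when $a$ and $b$ are constant. In the other direction,
Ne\v cas and \v St\'\i pl \cite{NS} adapt De Giorgi's example to an
anisotropic elasticity tensor. We know of no earlier isotropic example.

Milton and Cherkaev \cite{MC} and Camar-Eddine and Seppecher \cite{CS} show
that anisotropic tensors arise as limits of isotropic media of high contrast.
We do not use their theorems, but they make our first result plausible in the
compressible case, and the idea of imitating a mechanism by a medium of high
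contrast comes from that subject. That a passive electrical network can have
gain greater than one is an old observation in circuit theory \cite{Ep}. We
treat self-similar media by Floquet theory, as in Kuchment \cite{Ku}.

Unbounded solutions of equations with complex matrix coefficients were found
by Maz'ya, Nazarov, and Plamenevskii \cite{MNP} and Frehse \cite{Fr}. The
integrability of solutions for $q<q_\theta$ belongs to the theory of
$p$-ellipticity of Cialdea and Maz'ya \cite{CM}, Carbonaro and
Dragi\v cevi\'c \cite{CD}, and Dindo\v s and Pipher \cite{DP}. See
\cite{Eg,EHRT} for the corresponding semigroup bounds. Our contribution is that
this range is optimal for each $\theta$, even for scalar conductivities.

Our examples have large contrast, which we do not estimate. Their singularity
is interior, so they do not decide the $L^p$ mixed problem for systems with
constant coefficients.

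Section \ref{Prelim} fixes the notation and shows how a singular solution
rules out (\ref{GB}). Section \ref{Networks} passes from networks to elliptic
systems. The three results above are Theorems \ref{LameTheorem},
\ref{SystemTheorem}, and \ref{ComplexTheorem}.

\section{Preliminary material and the weak formulation of the problem}
\label{Prelim}

Throughout, $n\geq3$, $B_r(x)$ is a ball, and $B_r=B_r(0)$. A {\em tensor} is
a linear map $A$ on real $m\times n$ matrices. Its blocks are the $m\times m$
matrices $A^{ij}$ for which the $i$th column of $A\xi$ is
$\sum_jA^{ij}\xi_j$. The dot denotes the Euclidean inner product, extended
bilinearly to complex vectors and matrices.

We use two types of tensors. A tensor is {\em strongly elliptic} if
$A\xi\cdot\xi>0$ for real $\xi\neq0$. No symmetry is assumed. For this type,
${\cal N}$ denotes the space of constant functions. A {\em Lam\'e tensor} has
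$m=n$ and
\begin{equation}\label{LameTensor}
A\xi=\mu\bigl(\xi+\xi^T+\beta({\rm tr}\,\xi)I\bigr),\qquad\mu>0,\quad
\beta>-2/n.
\end{equation}
The Lam\'e parameters are $\mu$ and $\lambda=\beta\mu$, so fixing $\beta$
fixes the Poisson ratio. For this type, ${\cal N}$ denotes the space of
infinitesimal rigid motions. By the case $\beta=\infty$ we mean the Stokes
system
\begin{equation}\label{Stokes}
\div\bigl(\mu(\nabla u+\nabla u^T)\bigr)=\nabla p,\qquad\div u=0,
\end{equation}
with $u\in H^1_{loc}$ and $p\in L^2_{loc}$.

For both types, $A\nabla u\cdot\nabla v=0$ if $u$ or $v$ lies in ${\cal N}$.
Two elements of ${\cal N}$ that agree on an open piece of a hyperplane are
equal. On a bounded Lipschitz domain $U$,
\begin{equation}\label{Korn}
\|u\|_{H^1(U)}^2\leq C\int_U A\nabla u\cdot\nabla u+|u|^2\,dx,
\end{equation}
and $\int_UA\nabla u\cdot\nabla u\,dx$ vanishes only for $u\in{\cal N}$. For
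Lam\'e tensors this is Korn's inequality \cite{OSY}. By Rellich's theorem, the
energy is coercive on each closed subspace on which it is definite.

Variable coefficients will always take values in a compact set of tensors of
one type. We assume that $D$ has non-empty interior in $\partial\Omega$, and
write $H^1_D$ for the closure in $H^1(\Omega)$ of the smooth functions that
vanish near $D$. By the Lax--Milgram theorem, there is a unique {\em weak
solution} of (\ref{MP}), that is, a unique $u\in H^1_D$ with
$$
\int_\Omega A\nabla u\cdot\nabla\phi\,dx=-\int_\Omega f\cdot\phi\,dx,\qquad
\phi\in H^1_D.
$$
A {\em Green function} is a matrix $G$ with $G(x,\cdot)\in L^1(\Omega)$ such
that, for each $f\in C(\bar\Omega)$, we have
$u(x)=\int_\Omega G(x,y)f(y)\,dy$ for almost every $x$. For the positive
result we also assume the {\em corkscrew condition} of \cite{TOB,TKB}. It
requires that for $x$ in the relative boundary of $D$ and $0<r<r_0$, there be
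$x_r\in D$ with $|x-x_r|\leq r$ and $\dist(x_r,N)\geq r/M$.

\begin{proposition}\label{NoGreen}
Let $0\in\Omega$ and $2<q\leq\infty$. Suppose that $u\in H^1_{loc}(\Omega)$
solves $Lu=0$ and is not in $L^q(B_r)$ for any $r>0$. Then there is
$f\in C(\bar\Omega)$ for which the weak solution of (\ref{MP}) is not in
$L^q(\Omega)$. In particular, no Green function satisfies (\ref{GB}).
\end{proposition}

\begin{proof}
Choose $r$ with $B_{6r}\subset\Omega$. Put $U=\{2r<|x|<5r\}$ and
$U'=\{3r<|x|<4r\}$, and write $Sf$ for the solution of (\ref{MP}). If the
conclusion is false, the closed graph theorem gives
$\|Sf\|_{L^q(\Omega)}\leq C\|f\|_\infty$.

Let $g\in C_c^\infty(B_r)$ and let $v$ solve the adjoint problem with data
$g$. Since $\int f\cdot v=\int g\cdot Sf$, we have
$\|v\|_{L^1(\Omega)}\leq C\|g\|_{q'}$. In $U$ the function $v$ solves the
homogeneous adjoint system. The Caccioppoli and Sobolev inequalities give a
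reverse H\"older inequality for $v$ there, and the usual interpolation
argument lowers the exponent on its right-hand side to one. Hence
$$
\|v\|_{H^1(U')}\leq C\|v\|_{L^1(U)}\leq C\|g\|_{q'}.
$$
Let $\eta\in C_c^\infty(B_{4r})$ equal one on $B_{3r}$. Testing the equation
for $v$ with $\eta u$ and the equation for $u$ with $\eta v$ gives
$$
\int g\cdot u\,dx=\int_{U'}A\nabla u\cdot(v\otimes\nabla\eta)
-A(u\otimes\nabla\eta)\cdot\nabla v\,dx.
$$
The right-hand side is bounded by $C\|g\|_{q'}$. Thus $u\in L^q(B_r)$, a
contradiction. Finally, (\ref{GB}) would make every $Sf$ bounded.
\end{proof}

We also need a standard fact about Fredholm operators.

\begin{lemma}\label{Hurwitz}
Let $\Phi(\tau,\epsilon)$ be a holomorphic family of bounded operators between
two Hilbert spaces, $(\tau,\epsilon)\in\complexes^2$. Suppose that
$\Phi(\tau,0)$ is Fredholm of index zero for all $\tau$, is invertible for
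some $\tau$, and has a kernel for $\tau=\tau_0$. Then for small $\epsilon$
there are numbers $\tau_\epsilon$, tending to $\tau_0$ as $\epsilon\to0$, for
which $\Phi(\tau_\epsilon,\epsilon)$ has a kernel.
\end{lemma}

\begin{proof}
Split off the kernel and cokernel of $\Phi(\tau_0,0)$. Near $(\tau_0,0)$ the
remaining block is invertible, so $\Phi$ has a kernel exactly when the
determinant $d(\tau,\epsilon)$ of the Schur complement vanishes. By the
analytic Fredholm theorem, $\tau_0$ is an isolated zero of $d(\cdot,0)$. Now
apply Hurwitz's theorem.
\end{proof}

\section{Singular solutions from self-similar networks}\label{Networks}

Fix one type of tensor. A {\em link} is an open rectangular box, in any
orientation, with a constant tensor and two or more {\em terminals}. The
terminals are disjoint closed $(n-1)$-dimensional rectangles. Each is a whole
face of the box or lies in the interior of a face. A {\em network} is a
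collection of links with a partition of their terminals into classes called
{\em nodes}. One node may be designated as the {\em ground}. We always assume
that any two nodes are joined by a chain of links.

A {\em state} $u$ assigns an element of ${\cal N}$ to each node, with zero at
the ground. It also assigns to each link an $H^1$ function whose trace on each
terminal is the element given at the corresponding node. Complex values are
allowed. The state is an {\em equilibrium} if
\begin{equation}\label{Equilibrium}
\sum_{{\rm links}\ C}\int_CA_C\nabla u\cdot\nabla v\,dx=0
\end{equation}
for every state $v$ that vanishes on all but finitely many links and nodes.
For the Stokes system we use the tensors (\ref{LameTensor}) with $\beta=0$ and
require states to have zero divergence in the links.

In an equilibrium, the function on a link is determined by its terminal
values. The corresponding term of (\ref{Equilibrium}) is then a bilinear form
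in the terminal values of $u$ and $v$, which we call the {\em response} of the
link. Thus (\ref{Equilibrium}) reduces to one linear equation, with values in
the dual of ${\cal N}$, at each node other than the ground. In the strongly
elliptic case, translation does not change the response, and dilation by $t$
multiplies it by $t^{n-2}$. After multiplying its tensor by a constant, we may
therefore make such a link as small as we like and put it anywhere.

A network is {\em self-similar with ratio} $\rho\in(0,1)$ if the following
conditions hold.
\begin{itemize}
\item The links have disjoint closures, and these miss some closed ray from
the origin.
\item The map $x\mapsto\rho x$ permutes the links with their tensors and
terminals, with finitely many orbits. It also permutes the nodes and fixes the
ground.
\item Each node other than the ground has finitely many terminals.
\end{itemize}
A state or function has {\em exponent} $\tau\in\complexes$ if
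$u(\rho x)=\rho^\tau u(x)$.

\begin{theorem}\label{Realization}
Suppose that a self-similar network has a non-zero equilibrium with exponent
$\tau_0$, and let $q<\infty$ satisfy
\begin{equation}\label{Window}
\frac{2-n}2<\re\tau_0<-\frac nq<0.
\end{equation}
Let $A_0$ be any tensor of the given type. Then there are $\epsilon>0$ and
coefficients $A(x)=A(\rho x)$, whose values are $\epsilon^{-1}A_0$,
$\epsilon A_0$, and the tensors of the links, such that $\div A\nabla u=0$ has
a real solution $u\in H^1_{loc}(\reals^n)$ that is not in $L^q(B_r)$ for any
$r>0$. The same holds for the Stokes system.
\end{theorem}

\begin{proof}
We begin by giving each node a body. Erect a short right prism on each
terminal, outside its link. If there is a ground, give it also a narrow
circular cone around the free ray. Join the pieces that belong to one node by
arcs, and thicken the arcs to thin tubes. We make these choices for one
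representative of each orbit and then dilate. Since $n\geq3$, arcs in general
position miss one another and their dilates, and thin tubes around them do not
disconnect the complement.

Let $U_0$ be the union of the bodies, $U_1$ the union of the links, and $U_2$
the complement of $\overline{U_0\cup U_1}$. The bodies are connected and have
disjoint closures in $\reals^n\setminus\{0\}$. Each touches the links exactly
along the terminals of its node. The sets $U_0$, $U_2$, and the interior of
$\overline{U_0\cup U_1}$ are locally Lipschitz away from the origin, and $U_2$
is connected. We let $A$ be $\epsilon^{-1}A_0$ on $U_0$, the tensor of the
link on each link, and $\epsilon A_0$ on $U_2$.

Next we set up the Floquet problem. Choose a smooth real function $h$ on
$\reals^n\setminus\{0\}$ with $h(\rho x)=h(x)+\log\rho$ that is constant on
each body other than the ground. This is possible because these bodies have
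disjoint compact closures and form a locally finite family. Let $H_0$ be the
space of complex functions in $H^1_{loc}(\reals^n\setminus\{0\})$ with
exponent zero, with the norm of $H^1(Y)$, where $Y=\{\rho<|x|<1\}$. For
$w,z\in H_0$ put
$$
u=e^{\tau h}w,\qquad v=e^{(2-n-\tau)h}z,
$$
and write
\begin{equation}\label{Form}
\int_YA\nabla u\cdot\nabla v\,dx
=\epsilon^{-1}b_0(w,z)+b_1(w,z)+\epsilon b_2(w,z),
\end{equation}
where $b_j$ comes from $Y\cap U_j$. The forms $b_j$ do not depend on
$\epsilon$. They are polynomials in $\tau$, and $\tau$ occurs only in terms in
which $w$ or $z$ is not differentiated.

If $\phi$ has compact support in $\reals^n\setminus\{0\}$, then
$v=\sum_k\rho^{-k(2-n-\tau)}\phi(\rho^k\cdot)$ has exponent $2-n-\tau$, and a
change of variables gives
\begin{equation}\label{Unfold}
\int_YA\nabla u\cdot\nabla v\,dx=\int_{\reals^n}A\nabla u\cdot\nabla\phi\,dx.
\end{equation}
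Hence $u$ is a solution away from the origin if (\ref{Form}) vanishes for all
$z\in H_0$.

Let $H_1$ consist of the functions in $H_0$ that vanish on the body of the
ground and belong to ${\cal N}$ on every other body. Let $H_2$ consist of those
that vanish on $U_0\cup U_1$. By the choice of $h$, the form $b_0$ vanishes
when either argument is in $H_1$. The form $b_1$ vanishes when either argument
is in $H_2$. By the extension theorem for Lipschitz sets, $w\mapsto u$
identifies $H_1/H_2$ with the states of exponent $\tau$. Each state of
exponent $2-n-\tau$ is a sum of dilates of a finitely supported state, as in
(\ref{Unfold}). Thus the given equilibrium provides $w\in H_1\setminus H_2$
such that
\begin{equation}\label{Kernel}
b_1(w,z)=0\quad\mbox{for all }z\in H_1,\qquad\mbox{when }\tau=\tau_0.
\end{equation}

Write $H_0=Z_0\oplus H_1$ and $H_1=Z_1\oplus Z_2$ as orthogonal sums, with
$Z_2=H_2$. Define an operator from $H_0$ to $Z_0^*\times Z_1^*\times Z_2^*$ by
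$$
\Phi(\tau,\epsilon)w=\Bigl((b_0+\epsilon b_1+\epsilon^2b_2)(w,\cdot)|_{Z_0},\
(b_1+\epsilon b_2)(w,\cdot)|_{Z_1},\ b_2(w,\cdot)|_{Z_2}\Bigr).
$$
This operator is a polynomial in $\tau$ and $\epsilon$. For $\epsilon>0$, its
kernel consists of the $w$ for which (\ref{Form}) vanishes for all $z$. For
$\epsilon=0$ it is block triangular, and its diagonal blocks are the forms
$b_j$ on $Z_j\times Z_j$.

We claim that the diagonal blocks are invertible at $\tau_1=(2-n)/2$. At this
value $u$ and $v$ carry the same real weight, so $b_j(w,w)$ is the energy of
$u$ in $Y\cap U_j$ when $w$ is real. No non-zero element of ${\cal N}$ has
exponent $\tau_1$, since $\rho^{\tau_1}>1$. If $b_0(w,w)=0$, then $u$ is in
${\cal N}$ on each body, and so it vanishes on the body of the ground. Hence
$w\in H_1$. If $w\in H_1$ and $b_1(w,w)=0$, then $u$ is a single element of
${\cal N}$ on the connected network, and so $w\in H_2$. If $w\in H_2$ and
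$b_2(w,w)=0$, then $w=0$. Thus each $b_j$ is definite on $Z_j$. By
(\ref{Korn}), Rellich's theorem, and the extension theorem, it is coercive
there. This proves the claim.

Changing $\tau$ changes each block by a compact operator. Hence the diagonal
blocks and $\Phi(\tau,0)$ are Fredholm of index zero for all $\tau$. Now take
$\tau=\tau_0$. If the last block has a kernel, so does $\Phi(\tau_0,0)$.
Otherwise that block is invertible, and we may add an element of $Z_2$ to the
function $w$ of (\ref{Kernel}) to obtain a non-zero element of the kernel of
$\Phi(\tau_0,0)$.

Lemma \ref{Hurwitz} now gives, for small $\epsilon>0$, a non-zero solution $u$
in $\reals^n\setminus\{0\}$ whose exponent $\tau$ also satisfies
(\ref{Window}). We have
\begin{eqnarray*}
\int_{\rho^kY}|\nabla u|^2+|x|^{-2}|u|^2\,dx&=&C\rho^{k(n-2+2\re\tau)},\\
\int_{\rho^kY}|u|^q\,dx&=&\rho^{k(n+q\re\tau)}\int_Y|u|^q\,dx.
\end{eqnarray*}
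The first sequence is summable over $k\geq0$ and the second is not. Since a
point has zero capacity, $u$ belongs to $H^1_{loc}(\reals^n)$ and is a
solution across the origin. Its real part or its imaginary part has the
required properties.

For the Stokes system we keep the same spaces, with no constraint on the
divergence, and add one unknown and one equation. We write the pressure as
$p=\mu|x|^{-1}e^{\tau h}\pi$, where $\pi$ is locally square integrable with
exponent zero. We add $-\int_Yp\div v\,dx$ to (\ref{Form}), distributing it
among the $b_j$, and we append the component $e^{-\tau h}\div u\in L^2(Y)$ to
$\Phi$. The operator $\Phi(\tau,0)$ is again block triangular. Its $j$th
diagonal block is the saddle point problem on $Z_j\times L^2(Y\cap U_j)$.

At $\tau_1$ the energy form is coercive on $Z_j$, so this block is invertible
provided that $z\mapsto\div v$ maps $Z_j$ onto $L^2(Y\cap U_j)$. By the
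inequality of Ne\v cas on Lipschitz sets, the range is closed and of finite
codimension. See \cite[Chapter I]{GR} for both facts. A pressure that
annihilates the range is locally constant in $U_j$. For $j=0,1$ it vanishes,
because the normal component of $v$ is free on the part of the boundary that
faces $U_2$. For $j=2$ it vanishes because $U_2$ is connected and no non-zero
constant has exponent $\tau_1-1$.

In the same way, the divergence maps the functions on a link that vanish on
its terminals onto $L^2$ of the link. Hence the equilibrium has a pressure for
which (\ref{Kernel}) holds. The rest of the argument is unchanged. The
pressure that we obtain has exponent $\tau-1$, so it is square integrable near
the origin. The velocity is not zero, since otherwise the pressure would be
constant and hence zero.
\end{proof}

\section{The Green function for the Lam\'e system}\label{Lame}

The network in this section is an infinite train of levers hinged on a common
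frame.

\begin{theorem}\label{LameTheorem}
Let $n\geq3$, $-2/n<\beta\leq\infty$, and $2n/(n-2)<q<\infty$. There is a
function $\mu$ on $\reals^n$ with three positive values and
$\mu(x/2)=\mu(x)$ for which the system
$$
\div\bigl(\mu(\nabla u+\nabla u^T)\bigr)+\nabla(\beta\mu\div u)=0,
$$
or the Stokes system (\ref{Stokes}) if $\beta=\infty$, has a solution
$u\in H^1_{loc}(\reals^n)$ that is not in $L^q(B_r)$ for any $r>0$.

For $\beta<\infty$, the estimate (\ref{GB}) fails for this system in every
$\Omega$ containing the origin and for every choice of $D$.
\end{theorem}

\begin{proof}
Let $\rho=1/2$, choose a real $\tau_0$ satisfying (\ref{Window}), and put
$\zeta_0=\rho^{\tau_0}$. Then $1<\zeta_0<\zeta_1$, where
$\zeta_1=\rho^{(2-n)/2}$.

Choose affinely independent points $y_1,\dots,y_{n-1}$ in the plane
$\{x_1=1,\ x_2=0\}$, all different from $e_1$. The rigid motions that vanish
at these points are the multiples of the rotation
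$$
\phi_0(x)=(-x_2,\,x_1-1,\,0,\dots,0).
$$
Put $y_0=se_1$, where $s=\rho(\zeta_0-1)/(\zeta_0-\rho)\in(0,\rho)$. We have
$\phi_0(y_0)=(s-1)e_2$ and $\phi_0(y_0/\rho)=(s/\rho-1)e_2$. Therefore
\begin{equation}\label{Gear}
\phi_0(y_0)=\zeta\phi_0(y_0/\rho)\quad\mbox{if and only if}\quad
\zeta=\zeta_0.
\end{equation}

For small $\eta>0$, center a cube of side $\eta$ at each of
$y_0,\dots,y_{n-1}$. Give it the shear modulus $\eta^{2-n}$ and take two
opposite faces as terminals. The links are these cubes and their dilates. The
points $y_j$ lie on different rays, so the links have disjoint closures and
miss some ray when $\eta$ is small. The nodes are the ground and a sequence
$P_k$, $k\in{\bf Z}$. For $j\geq1$, the link at $\rho^ky_j$ joins $P_k$ to the
ground. The link at $\rho^ky_0$ joins $P_k$ to $P_{k+1}$.

The response of the unit cube centered at the origin, with $\mu=1$, depends
only on the differences of the rigid motions on its two terminals. It is a
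symmetric form ${\cal Q}$ on ${\cal N}$. It is positive definite, because a
function of zero energy is a single rigid motion. By scaling, the response of
the link at $y_j$ to differences $d$ and $d'$ is
$$
{\cal Q}_j^\eta(d,d')={\cal Q}\bigl(d(y_j+\eta\,\cdot),\,
d'(y_j+\eta\,\cdot)\bigr).
$$
This is a polynomial in $\eta$. At $\eta=0$ it is a positive definite form in
the vectors $d(y_j)$ and $d'(y_j)$. In other words, a small link acts as a
ball joint.

Put $\zeta=\rho^\tau$ and $\zeta^*=\rho^{2-n}/\zeta$. A state of exponent
$\tau$ with the value $\phi$ at $P_0$ has the value $\zeta\phi(\cdot/\rho)$ at
$P_1$. Hence there is a non-zero equilibrium of exponent $\tau$ exactly when
the form
$$
M^\eta_\zeta(\phi,\chi)=\sum_{j=1}^{n-1}{\cal Q}^\eta_j(\phi,\chi)
+{\cal Q}^\eta_0\bigl(\phi-\zeta\phi(\cdot/\rho),\,
\chi-\zeta^*\chi(\cdot/\rho)\bigr)
$$
on the complexification of ${\cal N}$ is singular.

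By (\ref{Gear}), $M^0_{\zeta_0}(\phi_0,\cdot)=0$. At $\zeta=\zeta_1$ we have
$\zeta^*=\zeta$, so $M^0_{\zeta_1}$ is real, symmetric, and non-negative. A
null vector would vanish at $y_1,\dots,y_{n-1}$, so it would be a multiple of
$\phi_0$, and it would then be zero by (\ref{Gear}). Thus the holomorphic
function $\zeta\mapsto\det M^0_\zeta$ has an isolated zero at $\zeta_0$. By
Hurwitz's theorem, $\det M^\eta_\zeta$ has a zero close to $\zeta_0$ for small
$\eta>0$.

We fix such an $\eta$ and obtain an equilibrium whose exponent satisfies
(\ref{Window}). Theorem \ref{Realization} gives the solution, with $\mu$ taking
the values $\epsilon^{-1}$, $\eta^{2-n}$, and $\epsilon$. The last assertion
follows from Proposition \ref{NoGreen}.
\end{proof}

\section{The Green function for strongly elliptic systems}\label{Systems}

Let ${\cal A}$ be a non-empty compact set of strongly elliptic tensors. We
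write ${\cal C}({\cal A})$ for the class of coefficients $a(x)A(x)$, where $A$
is a measurable function with values in ${\cal A}$, and $a$ is a positive
measurable function with $a$ and $1/a$ bounded. We call ${\cal A}$ {\em
triangular} if there are invertible real $m\times m$ matrices $P$ and $P'$
such that $PA^{ij}P'$ is upper triangular for all $A\in{\cal A}$ and all
$i,j$.

\begin{theorem}\label{SystemTheorem}
Let $n\geq3$.

a) If ${\cal A}$ is triangular, then for all coefficients in
${\cal C}({\cal A})$ the weak solutions of $Lu=0$ are locally H\"older
continuous. If $D$ satisfies the corkscrew condition, the mixed problem has a
Green function that satisfies (\ref{GB}).

b) If ${\cal A}$ is not triangular, there are coefficients in
${\cal C}({\cal A})$ with finitely many values, an exponent $q<\infty$, and a
solution $u\in H^1_{loc}(\reals^n)$ that is not in $L^q(B_r)$ for any $r>0$.
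For these coefficients, (\ref{GB}) fails in every $\Omega$ containing the
origin and for every choice of $D$.
\end{theorem}

To prove b) we must find a substitute for the lever. Consider finite networks
whose tensors are positive multiples of elements of ${\cal A}$, with three
distinct nodes called ground, input, and output. Prescribe the value $0$ at
the ground and $V\in\reals^m$ at the input, and impose the equilibrium
equations at all other nodes. There is a unique solution, and its value at the
output is $TV$ for an $m\times m$ {\em transfer matrix} $T$. Let ${\cal T}$ be
the closure of the set of transfer matrices.

The response of a link with two terminals has the form
$K(V_1-V_2)\cdot(W_1-W_2)$, where $KV\cdot V>0$ for $V\neq0$. We call $K$ the
{\em conductance} of the link. If the output is joined to the input by a
conductance $K$ and to the ground by a conductance $K'$, the transfer matrix
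is
\begin{equation}\label{Divider}
T=(K+K')^{-1}K.
\end{equation}

\begin{lemma}\label{Alternative}
Either some matrix in ${\cal T}$ has an eigenvalue of modulus greater than
one, or there is a complete flag of subspaces of $\reals^m$ that is invariant
under ${\cal T}$.
\end{lemma}

\begin{proof}
Taking $K'$ to be a multiple of $K$ in (\ref{Divider}) shows that $0$ and $I$
lie in ${\cal T}$. Exchanging the ground and the input replaces $T$ by $I-T$.

Let $T_1$ and $T_2$ be the transfer matrices of two networks. Multiply the
tensors of the second by $\delta$, identify the two grounds, and identify the
output of the first with the input of the second. Divide by $\delta$ the
equations at the nodes that belong only to the second network. At $\delta=0$
the resulting linear system is block triangular and invertible. Hence the
transfer matrix tends to $T_2T_1$ as $\delta\to0$.

Alternatively, identify the two grounds and the two inputs. Join a new output
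to the two old outputs by conductances $\delta tK$ and $\delta(1-t)K$, where
$0<t<1$. The same argument gives the limit $tT_1+(1-t)T_2$.

Thus ${\cal T}$ is convex and closed under products and under $T\mapsto I-T$.
Its linear span ${\cal B}$ is an algebra containing $I$. Since ${\cal T}$ is
convex and contains $0$, it has an interior point $T$ relative to ${\cal B}$.
The midpoint $I/2$ of $T$ and $I-T$ is then an interior point too.

Suppose that some $B\in{\cal B}$ has a non-real eigenvalue. For small $t>0$,
the matrix $T=I/2+tB$ lies in ${\cal T}$ and has a non-real eigenvalue $z$.
Some power $z^k$ has negative real part. Then $I-T^k\in{\cal T}$ has the
eigenvalue $1-z^k$, of modulus greater than one.

Suppose instead that every element of ${\cal B}$ has real spectrum. Take a
maximal chain of invariant subspaces of $\reals^m$. By Wedderburn's theorem,
${\cal B}$ acts on each successive quotient as a full matrix algebra over the
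real numbers, the complex numbers, or the quaternions. Unless the quotient has
real dimension one, such an algebra has an element with a non-real eigenvalue.
Hence the chain is a complete flag.
\end{proof}

\begin{lemma}\label{Invariant}
Let $E\subset\reals^m$ be a subspace invariant under ${\cal T}$. There is a
subspace $F$ of the same dimension such that $A^{ij}E\subset F$ for all
$A\in{\cal A}$ and all $i,j$.
\end{lemma}

\begin{proof}
Fix $A\in{\cal A}$ and a unit vector $e$. For $\sigma\in\reals^m$, put
$\xi=A^{-1}(\sigma\otimes e)$ and $V=\xi e$. Since
$\sigma\cdot V=A\xi\cdot\xi$, the map $\sigma\mapsto V$ is invertible. We
write $\sigma=K_{A,e}V$ and note that $K_{A,e}V\cdot V>0$ for $V\neq0$.

Consider a link $C_\ell$ with tensor $A$, whose axis is the segment from $0$
to $\ell e$, whose cross-section is a unit cube, and whose terminals are its
two ends. Let $u$ be the solution in this link with the terminal values $0$
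and $\ell V$. The linear function $\xi x$ solves the system and has zero
conormal derivative on the lateral faces. It can be corrected to have the
right terminal values by a function of bounded energy supported near the ends.
Hence $\|\nabla u-\xi\|_{L^2(C_\ell)}$ is bounded as $\ell\to\infty$. It
follows that
\begin{equation}\label{Rod}
\frac1\ell\int_{\partial C_\ell}u\otimes\nu\,d\sigma
=\frac1\ell\int_{C_\ell}\nabla u\,dx\longrightarrow\xi.
\end{equation}
Testing with $(x\cdot e)W/\ell$ shows also that the conductance $K_\ell$ of
the link satisfies $\ell K_\ell\to K_{A,e}$.

We claim that $u$ takes values in $E$ on $\partial C_\ell$ when $V\in E$. Let
$x$ be an interior point of a lateral face. The function $u$ is smooth up to
the boundary near $x$. Add a third terminal, a cube $\Sigma_\eta$ of side
$\eta$ centered at $x$ in that face, and make it the output. The new solution
$u_\eta$ is the Galerkin approximation to $u$ among the functions that are
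constant on $\Sigma_\eta$. Cutting $u$ off to the constant $u(x)$ near
$\Sigma_\eta$ changes its gradient by a bounded amount on a set of measure
$C\eta^n$. Hence $\|u-u_\eta\|_{H^1}\leq C\eta^{n/2}$. By the Sobolev trace
inequality, the average of $|u-u_\eta|$ over $\Sigma_\eta$ is at most
$C\eta^{1-n/2}\|u-u_\eta\|_{H^1}\leq C\eta$. Thus the output tends to $u(x)$.
It follows that $u(x)=\ell TV$ with $T\in{\cal T}$, which proves the claim.

By (\ref{Rod}), $\xi\in E\otimes\reals^n$ whenever $V\in E$. Writing
$F_e=K_{A,e}E$, we obtain $F_e\otimes e\subset A(E\otimes\reals^n)$ for every
$e$. Comparing dimensions gives
$$
A(E\otimes\reals^n)=\bigoplus_{j=1}^nF_{e_j}\otimes e_j.
$$
If all coordinates of $e$ are non-zero, it follows that $F_e\subset F_{e_j}$
for every $j$. So the spaces $F_{e_j}$ are all equal to one space $F_A$, and
$A^{ij}E\subset F_A$.

Finally, let $A'\in{\cal A}$, $K=K_{A,e_1}$, and $K'=K_{A',e_1}$. Using two
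long links and letting $\ell\to\infty$, we see that the matrix $T$ of
(\ref{Divider}) lies in ${\cal T}$. It is invertible, so $TE=E$. Since
$K'T=K(I-T)$, we obtain $F_{A'}=K'E\subset KE=F_A$. Thus $F_A$ does not depend
on $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SystemTheorem}]
We start with b). If ${\cal T}$ had an invariant complete flag $E_k$, then by
Lemma \ref{Invariant} every block of every tensor in ${\cal A}$ would map
$E_k$ into a fixed space $F_k$ of the same dimension. Since $F_k=A^{11}E_k$,
these spaces would form a flag, and ${\cal A}$ would be triangular. By Lemma
\ref{Alternative}, there is therefore a finite network whose transfer matrix
$T$ has an eigenvalue $\zeta_0$ with $|\zeta_0|>1$.

Eliminate all nodes of this network except the ground, the input, and the
output. The resulting response has the form
$\sum_{a,b=1}^2Y_{ab}V_b\cdot W_a$, where the index $1$ refers to the input
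and $2$ to the output. The matrix $Y_{22}$ is invertible and
$T=-Y_{22}^{-1}Y_{21}$.

Given $\rho\in(0,1)$, put $\kappa=\rho^{n-2}$. Shrink the links without
changing their responses, and place them in the shell $\rho<|x|<1$ away from
some ray. Take all dilates by powers of $\rho$ and merge all the grounds.
Identify the output of each copy with the input of the next smaller copy. If
$V_k$ is the value at the input of the $k$th copy, the equilibrium equations
are
$$
Y_{21}V_{k-1}+Y_{22}V_k+\kappa(Y_{11}V_k+Y_{12}V_{k+1})=0.
$$
They have a non-zero solution $V_k=\zeta^kV$, $\zeta\neq0$, when
$$
\det\bigl(Y_{21}+\zeta Y_{22}+\kappa\zeta(Y_{11}+\zeta Y_{12})\bigr)=0.
$$
For $\kappa=0$ the roots are the eigenvalues of $T$. For small $\kappa>0$
there is thus a root near $\zeta_0$, and it satisfies
$1<|\zeta|<\kappa^{-1/2}$. Writing $\zeta=\rho^{\tau_0}$, we obtain
(\ref{Window}) for some finite $q$. Theorem \ref{Realization} and Proposition
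\ref{NoGreen} give b).

Part a) follows from the scalar theory by standard arguments. After constant
changes of the unknown and of the test functions, all blocks are upper
triangular. The symbol $\sum A^{ij}e_ie_j$ is invertible for every unit vector
$e$ and every $A$ in the convex hull of ${\cal A}$. Each of its diagonal
entries therefore has a fixed sign, which we may take to be positive. So
$u^\alpha$ solves a real, uniformly elliptic scalar equation. Its right-hand
side is in divergence form and involves only $\nabla u^{\alpha'}$ with
$\alpha'>\alpha$.

Let $x\in\bar\Omega$ and $\Omega_r=\Omega\cap B_r(x)$. The scalar estimate
\cite{TOB,ER} states that there are $\delta>0$ and $r_0>0$ such that a
solution $w$ of a homogeneous real scalar equation in $\Omega_r$, with
homogeneous mixed conditions on $\partial\Omega\cap B_r(x)$, satisfies
$$
\int_{\Omega_s}|\nabla w|^2\,dy\leq C(s/r)^{n-2+2\delta}
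\int_{\Omega_r}|\nabla w|^2\,dy,\qquad0<s<r\leq r_0.
$$
In the interior this is the De Giorgi--Nash theorem. Let $u$ be such a local
solution of the system and put
$\omega_\alpha(r)=\int_{\Omega_r}|\nabla u^\alpha|^2$. Comparing $u^\alpha$
with the homogeneous scalar solution that agrees with it outside $B_r(x)$
gives
$$
\omega_\alpha(s)\leq C(s/r)^{n-2+2\delta}\omega_\alpha(r)
+C\sum_{\alpha'>\alpha}\omega_{\alpha'}(r).
$$
Descending induction on $\alpha$ and the iteration lemma
\cite[Chapter III, Lemma 2.1]{Gi} give the decay estimate for $u$ itself, with
a smaller $\delta$. By the lemmas of Morrey and Caccioppoli, $u$ is H\"older
continuous and
\begin{equation}\label{Sup}
\sup_{\Omega_{r/2}}|u|\leq Cr^{1-n/2}\|u\|_{L^{2^*}(\Omega_r)},\qquad
2^*=\frac{2n}{n-2}.
\end{equation}
The same holds for the adjoint system, which is also triangular.

Let the $\alpha$th row of $G_s(x,\cdot)$ solve the adjoint problem with data
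$e_\alpha\chi_{\Omega_s}/|\Omega_s|$. Let $s<r_0/2$, $|x-y|>4s$, and
$r=\min(|x-y|/2,r_0)$. Apply (\ref{Sup}) at $x$ to the solutions of (\ref{MP})
with $f$ supported in $B_r(y)$. The energy estimate and duality give
$$
\|G_s(x,\cdot)\|_{L^{2^*}(\Omega\cap B_r(y))}\leq Cr^{1-n/2}.
$$
Then (\ref{Sup}) for the adjoint system gives $|G_s(x,y)|\leq C|x-y|^{2-n}$.
The energy estimate also gives $\int_{\Omega_{4s}}|G_s(x,y)|\,dy\leq Cs^2$.
Hence $G_s(x,\cdot)$ has a weak limit in $L^1(\Omega)$ along a sequence
$s\to0$. The limit satisfies (\ref{GB}) and represents each solution of
(\ref{MP}) with $f\in C(\bar\Omega)$ at its Lebesgue points.
\end{proof}

\section{The optimal exponent for complex conductivities}\label{Complex}

Let $0<\theta<\pi/2$. We consider the systems
\begin{equation}\label{QSystem}
\sum_i\partial_i\bigl(Q(x)\partial_iu\bigr)=0,
\end{equation}
where $Q$ is a bounded, uniformly positive, real $m\times m$ matrix that turns
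no vector by more than $\theta$:
\begin{equation}\label{Angle}
Q(x)z\cdot z\geq\cos\theta\,|Q(x)z|\,|z|,\qquad z\in\reals^m.
\end{equation}
One example is multiplication on $\reals^2=\complexes$ by a complex
conductivity $\gamma$ with $|\arg\gamma|\leq\theta$. Another is a symmetric
matrix with condition number at most $(1+\sin\theta)/(1-\sin\theta)$. Indeed,
by the Kantorovich inequality, the largest angle by which a positive symmetric
matrix with condition number $\Lambda$ turns a vector has sine
$(\Lambda-1)/(\Lambda+1)$.

\begin{theorem}\label{ComplexTheorem}
Let $n\geq3$ and let $q_\theta$ be given by (\ref{qtheta}).

a) If (\ref{Angle}) holds, every weak solution of (\ref{QSystem}) is locally
in $L^q$ for all $q<q_\theta$.

b) For each finite $q>q_\theta$, there is a non-vanishing conductivity
$\gamma$ with finitely many values and $|\arg\gamma|\leq\theta$ for which
$\div\gamma\nabla u=0$ has a solution $u\in H^1_{loc}(\reals^n)$ that is not
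in $L^q(B_r)$ for any $r>0$. The same is true of (\ref{QSystem}) for a
symmetric $2\times2$ matrix $Q$ satisfying (\ref{Angle}).
\end{theorem}

\begin{proof}
Put $p_\theta=2/(1-\cos\theta)>2$, so that $q_\theta=np_\theta/(n-2)$.

Part a) is the known argument from $p$-ellipticity, which we recall. Let
$2\leq p<p_\theta$ and $\psi(u)=\min(|u|,k)^{p-2}u$. The derivative of $\psi$
is $\min(|u|,k)^{p-2}$ times a symmetric matrix with eigenvalues in $[1,p-1]$.
Such a matrix turns vectors by at most $\arcsin(1-2/p)<\pi/2-\theta$. Hence
$$
Q\partial_iu\cdot\partial_i\psi(u)\geq c\min(|u|,k)^{p-2}|\partial_iu|^2.
$$
Test the system with $\eta^2\psi(u)$ for a cutoff function $\eta$, and let
$k\to\infty$. We find that $u\in L^p_{loc}$ implies $|u|^{p/2}\in H^1_{loc}$,
and so $u\in L^{np/(n-2)}_{loc}$. Finitely many steps give a).

For b), let $J$ be a large odd integer and put
$$
t=2\pi/J,\qquad s=t\tan(\theta/2),\qquad w=s+it.
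$$
The half-angle formulas give $\re(e^{i\theta}w)=-s$ and
$\re(e^{i\theta}w^2)=-p_\theta s^2$. Define $\kappa$ by
\begin{equation}\label{Kappa}
\frac1\kappa=\frac{\re\bigl(e^{i\theta}(e^w-1)\bigr)}
{\re\bigl(e^{i\theta}(1-e^{-w})\bigr)}=1+p_\theta s+O(s^2).
\end{equation}
Thus $\kappa=e^{-ps}$, where $p\to p_\theta$ as $J\to\infty$. Define $\rho$ by
$\rho^{n-2}=\kappa$.

We use a network without a ground. Its nodes are the pairs
$(k,l)\in{\bf Z}\times({\bf Z}/J{\bf Z})$. We join $(k,l)$ to $(k+1,l\pm1)$ by
a link of conductance $\kappa^ke^{\pm i\theta}$. For $k=0$ we take small cubes
whose conductivities are positive multiples of $e^{\pm i\theta}$, and the
other links are their dilates by $\rho^k$. The network is connected because
$J$ is odd.

Give the node $(k,l)$ the value $V_{k,l}=e^{ks+ilt}$, regarded as a vector in
$\reals^2$. After division by $\kappa^kV_{k,l}$, the equilibrium equation at
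this node is
$$
\sum_\pm e^{\pm i\theta}\Bigl((e^{s\pm it}-1)
+\kappa^{-1}(e^{-s\mp it}-1)\Bigr)=0,
$$
which holds by (\ref{Kappa}). Since $V_{k+1,l}=e^sV_{k,l}$, this equilibrium
has the exponent
$$
\tau_0=\frac s{\log\rho}=-\frac{n-2}p.
$$
For large $J$ we have $p>2$ and $np/(n-2)<q$, and these inequalities are
(\ref{Window}). Theorem \ref{Realization}, with $A_0$ the identity, gives the
conductivity and the solution.

For the symmetric example, let $d\neq0$ be the difference of the terminal
values on a link with $k=0$. There is a positive symmetric matrix $K$ of
condition number $(1+\sin\theta)/(1-\sin\theta)$ with $Kd=e^{\pm i\theta}d$.
To find it, choose the eigenvectors so that $d$ is turned by the extreme angle
in the required sense, and then multiply by a positive constant. We replace
the conductivity of this link and of its dilates by the multiple of $K$ that
gives the conductances $\kappa^kK$. The values $V_{k,l}$ still form an
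equilibrium, and Theorem \ref{Realization} applies as before.
\end{proof}

\begin{remark}
For the conductivity in b), the Dirichlet semigroup $e^{tL}$ in a domain
$\Omega$ containing the origin is not uniformly bounded on $L^r(\Omega)$ for
any $r>q$. Otherwise, interpolation with its exponential decay on $L^2$ would
make $L^{-1}$ bounded on $L^q$, contrary to Proposition \ref{NoGreen}. Thus
$q_\theta$ is also the limit of the range in which the angle $\theta$ alone
can give a bounded semigroup.
\end{remark}

\end{document}
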